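\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hM}{\hat{\mathcal{M}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Kb}{\breve{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Spec}{Spec}
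\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[The wild McKay correspondence in mixed characteristic]{The wild McKay correspondence in mixed characteristic and a comparison of two weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Wood and Yasuda on the wild McKay correspondence, in both its motivic and its point counting form, over every complete discrete valuation ring with perfect residue field. To this end we construct the moduli space of torsors in mixed characteristic, and show that a crepant resolution forces the two weights found in the literature to agree. A motivic version of Bhargava's mass formula for $p$-adic fields follows.
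\end{abstract}

\maketitle

\section{Introduction}

Bhargava's mass formula \cite{Bh} counts the \'etale algebras of a given degree over a local field. Its coefficients are partition numbers, which also count the cells of the punctual Hilbert scheme of the plane \cite{ES}. Wood and Yasuda \cite{WY1} explained this coincidence as one instance of a conjectural extension of the McKay correspondence of Batyrev \cite{Ba} and Denef--Loeser \cite{DL} to wild quotient singularities. The purpose of this paper is to prove their conjecture.

Let $K$ be a local field with integer ring $\cO$ and residue field $\kappa$. Let $\tau:\Gamma\hookrightarrow\GL_n(\cO)$ be a faithful representation of a finite group, and put $V:=\AA^n_{\cO}$ and $X:=V/\Gamma$. A \emph{crepant resolution} is a proper birational morphism $f:Y\to X$ such that $Y$ is smooth over $\cO$ and $K_Y=f^*K_X$.

\begin{conjecture}[{\cite[Conjectures 5.12 and 5.17]{WY1}}]\label{conj}
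Suppose that $V\to X$ is \'etale in codimension one. Let $f:Y\to X$ be a crepant resolution and $Z$ its fiber over the origin $o\in X(\kappa)$.
\begin{enumerate}
\item There is a moduli space $\Delta_\Gamma$ over $\kappa$ of $\Gamma$-torsors over the local field, and
\[
[Z]=\int_{\Delta_\Gamma}\LL^{\bw}.
\]
\item If $\kappa=\FF_q$, then
\[
\sharp Z(\kappa)=\frac{1}{\sharp\Gamma}\sum_{\rho\in\Hom_{\mathrm{cont}}(G_K,\Gamma)}q^{\bw(\rho)}.
\]
\end{enumerate}
Here $\bw$ is the weight, recalled in Section \ref{sec:weights}.
\end{conjecture}

The main theorem of \cite{WY1} is assertion (2) for the Hilbert scheme of points. Yasuda \cite{Y17} later proved (2) for all $\tau$, but with $\bw$ replaced by a differently defined function, which we denote by $\bw'$. The two were known to agree for tame groups, for permutation representations, and for representations defined over the residue field (see \cite[Section 4]{WY2}). When $K=\kappa((t))$, Tonini and Yasuda \cite{TY} constructed $\Delta_\Gamma$, and Yasuda \cite{Y24} proved the motivic correspondence for stringy motives. Three problems were left open in \cite[Sections 7, 8 and 10]{Y21}: to construct the moduli space in mixed characteristic, to prove the motivic correspondence there, and to decide whether $\bw=\bw'$. We solve them, and obtain:

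\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro1}
Both assertions of Conjecture \ref{conj} hold, with the original weight $\bw$, for every local field and every $\tau$.
\end{thm}

This is deduced from two results. The first needs no resolution.

\begin{thm}[Theorems \ref{thm:moduli} and \ref{thm:volume}]\label{thm:intro2}
The moduli space $\Delta_\Gamma$ exists for every local field, and it is of finite type if $K$ has characteristic zero. If $V\to X$ is \'etale in codimension one, then the stringy motives of $X$ are
\[
M_{\st}(X)=\int_{\Delta_\Gamma}\LL^{n-\bv},\qquad M_{\st}(X)_o=\int_{\Delta_\Gamma}\LL^{\bw'}.
\]
\end{thm}

In general $\bw\ne\bw'$ (Example \ref{ex:differ}), and so the second formula becomes false if $\bw$ is used. The next result explains why the conjecture is nevertheless true as stated.

\begin{thm}[Theorem \ref{thm:weights}]\label{thm:intro3}
Under the hypotheses of Conjecture \ref{conj}, we have $\bw=\bw'$.
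\end{thm}

In the case of the Hilbert scheme we obtain a motivic refinement of the main theorem of \cite{WY1}, and a motivic Bhargava formula over every local field (Corollary \ref{cor:hilb}). The latter was known for $K=\kappa((t))$ \cite{Y24,Y24b}.

Our motivic identities hold in the completed Grothendieck ring of varieties modulo universal homeomorphisms, which is the standard coefficient ring in mixed characteristic. In this ring torsors are counted with their automorphisms. The identities imply those with ordinary classes in the coarser ring of \cite{Y24}, and in the ring of $l$-adic Galois representations (Proposition \ref{prop:coarse}). The last is one of the two choices of coefficients proposed in \cite[Section 5.1]{WY1}; we do not discuss the other, which is a semiring. As in \cite{TY}, the moduli space is determined only up to stratification and universal homeomorphism. We do not claim that the moduli functor is an algebraic stack, and we treat only linear actions.

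The description of arcs on $X$ by tuning submodules is due to Yasuda (see \cite{Y17,Y24}), following \cite{DL}, and our comparison of jets is modelled on the change of variables lemma of Denef and Loeser. The use of truncated integer rings, and of their agreement in mixed and equal characteristic, goes back to Krasner and Deligne \cite{De}. The proof of Theorem \ref{thm:intro3} combines this agreement with a descent by traces in the manner of Tate \cite{Ta}.

Section \ref{sec:prelim} collects facts on constructible sets. In Sections \ref{sec:moduli} and \ref{sec:weights} we construct the moduli space and the weights on it. Section \ref{sec:volume} computes stringy motives, and Section \ref{sec:compare} compares the two weights. Section \ref{sec:mckay} gives the proof of the conjecture and the application to the Hilbert scheme.

\subsection{Convention}

As in \cite{WY1}, a local field is a complete discrete valuation field with perfect, possibly infinite, residue field. We fix a uniformizer $\pi$ of $K$ and write $k$ for an algebraic closure of $\kappa$. Let $\Kb$ be the completed maximal unramified extension of $K$, let $R$ be its integer ring, and put $R_N:=R/\pi^N$. The valuation ring of $\Kb^{\sep}$ is $\bar R$, and the valuation $v$ is normalized by $v(\pi)=1$. The valuation of a vector or a polynomial is the minimum of those of its coefficients.

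We put $r:=\sharp\Gamma$. The group $\Gamma$ acts on $V(\cO)=\cO^n$ through $\tau$, and tuning submodules and fixed loci always refer to this action on $V$, as in \cite{WY2}. If $\kappa$ has characteristic zero, the perfection of a scheme means its reduction.

\section{Constructible sets and motivic measures}\label{sec:prelim}

\subsection{The Grothendieck ring}

A \emph{constructible set} is the set of $k$-points of a constructible subset of a $\kappa$-variety. A map is \emph{constructible} if its graph is. We use the following standard facts.
\begin{itemize}
\item A set defined from constructible sets by a first-order formula is constructible (Chevalley's theorem).
\item The quotient of a constructible set by a constructible equivalence relation is a constructible set, with constructible quotient map \cite{Po}.
\item After its source is stratified, a constructible map is a morphism of perfections.
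\end{itemize}
Thus a constructible set $C$ has a class $[C]$, invariant under constructible bijections, in the Grothendieck ring of $\kappa$-varieties modulo universal homeomorphisms \cite[Chapter 2]{CNS}. Let $\hM$ be obtained from this ring by adjoining $\LL^{\pm1/r}$ and completing with respect to dimension.

Every element of $R$ is uniquely $\sum_{i\ge0}[a_i]\pi^i$, where $[a_i]$ is the Teichm\"uller representative of $a_i\in k$. We call the $a_i$ its \emph{digits}. They identify $R_N$ with $k^N$, and the ring operations are constructible. For an integer $s$ which will be clear from the context, put $G_N:=\GL_s(R_N)$. Its class $\LL^{s^2(N-1)}\prod_{i<s}(\LL^s-\LL^i)$ is a unit of $\hM$.

We call $[C]\LL^a/[G_N]$ an \emph{effective term} of dimension $\dim C+a-\dim G_N$. A sum of effective terms converges if the dimensions tend to $-\infty$; otherwise we give it the value $\infty$. The virtual Poincar\'e polynomial extends continuously to $\hM$. It sends an effective term of dimension $a$ with $C\neq\emptyset$ to a series of degree $2a$ with positive leading coefficient. Hence effective terms never cancel. In particular, a convergent sum of them vanishes only if all the sets involved are empty.

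\begin{lem}\label{lem:free}
Let $G$ be $G_N$ or the kernel of $G_{N+1}\to G_N$. If $G$ acts freely and constructibly on $E$, then $[E]=[E/G][G]$.
\end{lem}

\begin{proof}
It suffices to find a constructible section, and by Noetherian induction it suffices to find one near a generic point of $E/G$. Let $F$ be the perfect closure of the residue field of that point. An $\bar F$-point of the fiber gives a continuous cocycle of $\Gal(\bar F/F)$ in $G(\bar F)$. The group $G$ is a successive extension of vector groups and possibly $\GL_s$, so the cocycle is trivial by Hilbert's Theorem 90. Thus the fiber has an $F$-point, which spreads out.
\end{proof}

\begin{lem}\label{lem:coset}
Let $E\subset S\times R_N^m$ be constructible, and suppose that each fiber over $S$ is a coset of a submodule of length $l$. Then $[E]=[S]\LL^l$.
\end{lem}

\begin{proof}
For a submodule, let $\pi^{a_i}R_N$, $0\le a_i\le N$, be the set of $i$th coordinates of its elements whose first $i-1$ coordinates vanish. Then $\sum(N-a_i)=l$. On a coset, once the first $i-1$ coordinates are fixed, the $i$th runs through a coset of $\pi^{a_i}R_N$. So the digits of the $i$th coordinate in positions $a_i,\dots,N-1$, taken for all $i$, map the coset bijectively onto $k^l$. The $a_i$ are constructible functions on $S$, and we stratify $S$ accordingly.
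\end{proof}

\subsection{Cylinders}

For a separated $\cO$-scheme $Y$ of finite type, $Y_N:=Y(R_N)$ is a constructible set. A \emph{cylinder} of level $N$ is the preimage in $Y(R)$ of a constructible subset of $Y_N$. By Greenberg's theorem \cite{Gr}, the image of $Y(R)$ in $Y_N$ equals the image of $Y_{N'}$ for some $N'\geq N$. Consequently,
\begin{equation}\label{eq:greenberg}
\text{for a morphism $Y\to Y'$, the image in $Y'_N$ of a cylinder is constructible.}
\end{equation}

Let $Y$ be flat of relative dimension $n$, and let $C\subset Y(R)$ be a cylinder all of whose points send the generic point into the smooth locus. With $C_N$ its image in $Y_N$, the element
\[
\mu(C):=[C_N]\LL^{-n(N-1)}\qquad(N\gg0)
\]
is independent of $N$. This is the motivic measure \cite{Seb}, \cite[Chapter 6]{CNS}. If $Y$ is smooth, any level $N$ of $C$ may be used, and $\mu(Y(R))=[Y_\kappa]$.

\begin{lem}\label{lem:small}
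\begin{enumerate}
\item Let $g\in R[t_1,\dots,t_n]$ be nonzero of degree at most $D\geq1$. For $N\ge b>v(g)$, the set $\{t\in R_N^n\mid v(g(t))\ge b\}$ has codimension at least $(b-v(g))/D$.
\item Let $Y$ be integral and smooth over $\cO$, and $h$ a nonzero function on $Y$. For every cylinder $C$ we have $\mu(C)=\sum_{b\ge0}\mu(C\cap\{v(h)=b\})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $v(g)=0$ and that $g\bmod\pi$ is not constant. After a linear change of variables, $g\bmod\pi$ is monic in $t_n$ up to a scalar. For fixed $t_1,\dots,t_{n-1}$, the polynomial $g$ in $t_n$ is then a product of at most $D$ primitive linear factors over an algebraic closure. One of them has valuation at least $b/D$ at $t_n$. So $t_n$ lies in one of at most $D$ classes modulo $\pi^{\lceil b/D\rceil}$.

(2) Cover $Y$ by affine open sets \'etale over $\AA^n_\cO$. On each of them, $h$ divides a nonzero polynomial in the coordinates, namely the constant term of a minimal algebraic equation for $h$. The induced maps on $R_N$-points have finite fibers. By (1), the dimension of $\mu(\{v(h)\ge b\})$ tends to $-\infty$.
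\end{proof}

\section{The moduli space of torsors}\label{sec:moduli}

Let $H$ be a finite group of order $s$. By an \emph{$H$-torsor} we mean an \'etale $\Kb$-algebra $M$ with an $H$-action making $\Spec M$ a torsor over $\Kb$. Let $\Delta_H$ be the set of isomorphism classes of $H$-torsors. Let $\Delta_H^d$ be the subset where the discriminant of the integer ring $\cO_M$ has valuation $d$.

Since $k$ is algebraically closed, $\cO_M=R[\alpha]=R[T]/(\varphi)$ for some $\alpha$. Indeed, in each factor we may add a constant to a uniformizer, choosing the constants distinct modulo $\pi$. The norm of $\varphi'(\alpha)$ is the discriminant up to sign, and so
\begin{equation}\label{eq:different}
\varphi'(\alpha)=\prod_{\gamma\ne1}(\alpha-\gamma\alpha)\quad\text{divides }\pi^d.
\end{equation}

\subsection{Truncated orders}

Let $\cA$ be the affine $\cO$-scheme of structures of a commutative unital algebra with $H$-action on the free module of rank $s$. The group $\GL_s$ acts on it by change of basis. Let $P^d\subset\cA(R)$ be the set of structures isomorphic to $\cO_M$ for some $M\in\Delta_H^d$.

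\begin{lem}\label{lem:cylinder}
$P^d$ is a cylinder of level $d+2$.
\end{lem}

\begin{proof}
An element $A\in\cA(R)$ lies in $P^d$ exactly when the following hold.
\begin{itemize}
\item Its discriminant has valuation $d$.
\item It is regular; equivalently, the radical of $A/\pi^2$ is principal.
\item For each $\gamma\ne1$, the ideal generated by all $\gamma a-a$ contains $\pi^d$.
\end{itemize}
The last condition implies that $H$ acts freely on the $s$ geometric points of $A[1/\pi]$, and it is necessary by (\ref{eq:different}). Since $A$ is $\pi$-adically complete, it can be checked modulo $\pi^{d+1}$. All three are first-order conditions on $A/\pi^{d+2}$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $A,A'\in P^d$ and $N>d$.
\begin{enumerate}
\item Two $R$-algebra homomorphisms $A\to A'$ which agree modulo $\pi^{d+1}$ are equal.
\item If $A\equiv A'\bmod\pi^{N+d}$, then there is an equivariant isomorphism $A\to A'$ whose matrix is the identity modulo $\pi^N$.
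\end{enumerate}
\end{lem}

\begin{proof}
Write $A=R[\alpha]=R[T]/(\varphi)$. Let $\beta,\beta'\in A'$ be roots of $\varphi$ which are congruent modulo $\pi^{d+1}$. Then $0=(\beta'-\beta)(\varphi'(\beta)+(\beta'-\beta)u)$ for some $u\in A'$. By (\ref{eq:different}) the second factor is $\varphi'(\beta)$ times a unit, hence not a zero divisor. This proves (1).

For (2), let $\alpha'\in A'$ have the same coordinates as $\alpha$. Then $\varphi(\alpha')\equiv0\bmod\pi^{N+d}$, and $\varphi'(\alpha')$ divides $\pi^d$. Hensel's lemma gives a root $\beta\equiv\alpha'\bmod\pi^N$. The homomorphism $\alpha\mapsto\beta$ is the identity modulo $\pi^N$, so it is an isomorphism. It is equivariant by (1).
\end{proof}

For $N>d$, let $D_N^d$ be the set of isomorphism classes of pairs $(M,\be)$, where $M\in\Delta^d_H$ and $\be$ is an $R_N$-basis of $\cO_M/\pi^N$.

\begin{thm}\label{thm:moduli}
The sets $D_N^d$ and $\Delta_H^d=D_N^d/G_N$ are naturally constructible sets, and the structure on $\Delta_H^d$ is independent of $N$. The action of $G_N$ on $D_N^d$ is constructible, and the stabilizer of $(M,\be)$ is the finite group $\Aut(M)$. If $K$ has characteristic zero, then $\Delta_H^d$ is empty for $d\gg0$.
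\end{thm}

\begin{proof}
By Lemma \ref{lem:rigid}(2), the surjection $P^d\to D_N^d$ factors through the image $P^d_{N+d}\subset\cA_{N+d}$. Moreover, two points of $P^d_{N+d}$ have the same image if and only if they are conjugate under the kernel of $G_{N+d}\to G_N$. The set $P^d_{N+d}$ is constructible by (\ref{eq:greenberg}), and this equivalence relation is constructible. So $D_N^d$ is a constructible set with a constructible $G_N$-action.

The maps $D^d_{N+1}\to D^d_N$ are constructible and induce bijections on orbit sets. The stabilizers are given by Lemma \ref{lem:rigid}(1). In characteristic zero, the usual bound on the different \cite[III, \S6]{Se} gives $d\le s(1+v(s))$.
\end{proof}

Thus $\Delta_H=\bigsqcup_d\Delta_H^d$ is a countable disjoint union of $\kappa$-varieties, and a finite one in characteristic zero. Proposition \ref{prop:families} will characterize this structure in terms of families of torsors.

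\subsection{Integrals over the moduli space}

\begin{defn}
For a constructible $C\subset\Delta_H^d$ with preimage $D_N(C)\subset D_N^d$, put
\[
\{C\}:=[D_N(C)]/[G_N]\in\hM.
\]
Let $C\subset\Delta_H$ and $c:C\to\frac1r\ZZ$ be constructible on every $\Delta_H^d$. We define
\[
\int_C\LL^c:=\sum_{d,a}\{\Delta_H^d\cap c^{-1}(a)\}\LL^a\in\hM\cup\{\infty\}.
\]
\end{defn}

The kernel of $G_{N+1}\to G_N$ acts freely on $D_{N+1}^d$ with quotient $D_N^d$. So $\{C\}$ is independent of $N$, by Lemma \ref{lem:free}. This is the usual way of assigning a class to a quotient stack \cite{Ek}.

Let $\hM'$ be defined like $\hM$, but with the additional relation of \cite{Y24}: $[W]=[S]\LL^m$ whenever there is a morphism $W\to S$ each of whose geometric fibers is universally homeomorphic to the quotient of $\AA^m$ by a finite group. The $l$-adic realization respects this relation, because the compactly supported cohomology of such a fiber is $\QQ_l(-m)$, placed in degree $2m$.

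\begin{prop}\label{prop:coarse}
In $\hM'$ we have $\{C\}=[C]$.
\end{prop}

\begin{proof}
Let $W:=R_N^s$ be the standard $G_N$-module and $E:=D_N(C)\times W^m$. The stabilizers on $D_N(C)$ are finite and act faithfully on $W$. So $G_N$ acts freely on $E$ outside a subset of codimension at least $m$. By Lemma \ref{lem:free},
\[
\{C\}=\lim_{m\to\infty}[E/G_N]\LL^{-sNm}.
\]

Consider a generic point of $C$, and let $F$ be the perfect closure of its residue field. An $\bar F$-point of $D_N(C)$ above it, with stabilizer $A$, identifies the geometric fiber of $E/G_N\to C$ with the perfect affine variety $W^m_{\bar F}/A$. Another choice changes this identification by an isomorphism induced by an element of $G_N(\bar F)$. Hence this structure of a variety descends to $F$. It spreads out to a family over a dense open set, whose geometric fibers are all, up to universal homeomorphism, quotients of $\AA^{sNm}$ by finite groups. By Noetherian induction, $[E/G_N]=[C]\LL^{sNm}$ in $\hM'$.
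\end{proof}

\section{Weights}\label{sec:weights}

From now on $H$ is a subgroup of $\Gamma$, of order $s$. The \emph{tuning submodule} $\Xi_M\subset\cO_M^n$ of an $H$-torsor $M$ consists of the equivariant morphisms $\Spec\cO_M\to V$. It is a saturated $R$-submodule, free of rank $n$ \cite[Section 3]{WY1}.

The choice of a geometric point of $\Spec M$ gives a homomorphism $\rho:G_{\Kb}\to H$. Evaluation at that point identifies $\Xi_M$ with
\[
\Xi_\rho=\{z\in\bar R^n\mid\sigma*z=z\text{ for all }\sigma\in G_{\Kb}\},\qquad\sigma*z:=\tau(\rho(\sigma))\,\sigma(z).
\]
We pass freely between the two descriptions. Let $I$ be the image of $\rho$, and $\bar\Xi_\rho$ the image of $\Xi_\rho$ under reduction to $k^n$. Then $\bar\Xi_\rho$ is a subspace of $(k^n)^I$.

\begin{defn}
Let $\bv(M)$ be the valuation of the determinant of a basis of $\Xi_\rho$. The two \emph{weights} are
\[
\bw(M):=n-\dim(k^n)^I-\bv(M),\qquad\bw'(M):=n-\dim\bar\Xi_\rho-\bv(M).
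\]
The weights of a homomorphism $G_K\to H$ are those of its restriction to the inertia group $G_{\Kb}$.
\end{defn}

Here $\bw$ is the weight of \cite[Definition 3.7]{WY1}, and $\bw'$ is that of \cite{Y17,WY2}. In the latter papers, $n-\dim\bar\Xi_\rho$ appears as the dimension of the kernel of the reduction of the matrix of a basis of $\Xi_\rho$. We always have $\bw\le\bw'$.

\begin{example}\label{ex:differ}
Let $K=\QQ_2$ and $\Gamma=\ZZ/2$. Let $\tau$ be the sum of the sign representation and two copies of the regular representation, so that $V\to X$ is \'etale in codimension one. Take $M=\Kb(\sqrt2)$. The tuning submodule of the sign representation is $R\sqrt2$, which reduces to zero. That of the regular representation reduces onto the diagonal. Hence $\dim\bar\Xi_\rho=2$, whereas $\dim(k^5)^\Gamma=3$. Therefore $\bw'(M)=\bw(M)+1$.
\end{example}

\begin{lem}\label{lem:tuning}
For $M\in\Delta_H^d$ we have $\pi^d\cO_M^n\subset\cO_M\Xi_M$. The functions $\bv$, $\bw$ and $\bw'$ are constructible on $\Delta^d_H$.
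\end{lem}

\begin{proof}
Let $e_i$ be a basis of $\cO_M$ and $e_i^*$ the dual basis for the trace form, so that $\pi^de_i^*\in\cO_M$. For $u\in\cO_M^n$, the element $\mathrm{tr}(u):=\sum_{\gamma\in H}\tau(\gamma)^{-1}(u\circ\gamma)$ lies in $\Xi_M$. The sum $\sum_ie_i^*\cdot(e_i\circ\gamma)$ is $1$ for $\gamma=1$ and $0$ otherwise. Hence $u=\sum_ie_i^*\,\mathrm{tr}(e_iu)$, which proves the inclusion.

The pairs $(A,z)$ with $A\in P^d$ and $z\in A^n$ equivariant form a cylinder in a closed subscheme of $\cA\times\AA^{sn}$. By (\ref{eq:greenberg}), the submodules $\Xi_M/\pi^N\subset(\cO_M/\pi^N)^n$ form a constructible family over $D_N^d$. Now $s\bv(M)$ is the length of $\cO_M^n/\cO_M\Xi_M$, which for $N>d$ can be computed modulo $\pi^N$. Next, $\dim\bar\Xi_\rho$ is the dimension of the image of $\Xi_M$ in $(\cO_M/\rad\cO_M)^n$. Finally, $I$ is the stabilizer of a maximal ideal of $\cO_M/\pi$. All of these have first-order descriptions.
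\end{proof}

\section{Stringy motives}\label{sec:volume}

In this section $\tau$ is any faithful representation, and $f:Y\to X$ is any proper birational morphism with $Y$ integral. The case $Y=X$ is allowed.

\subsection{Volumes of balls}

Choose a nonzero $h\in\cO[X]=\cO[V]^\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] For every $\gamma\ne1$, $h$ lies in the ideal $J_\gamma$ of the fixed point scheme $V^\gamma$.
\item[(b)] $Y$ is covered by finitely many affine \emph{charts}. Each of them is embedded as a closed subscheme of an affine space by a map $\phi=(P_1/h,\dots,P_m/h)$ with $P_i\in\cO[X]$.
\end{enumerate}
To find $h$, multiply a common denominator by the norms of nonzero elements of the $J_\gamma$. Over $X[1/h]$, the morphism $V\to X$ is a $\Gamma$-torsor and $f$ is an isomorphism, and every chart contains $X[1/h]$. By (a),
\begin{equation}\label{eq:separation}
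v(z-\gamma z)\le v(h(z))\qquad(z\in\bar R^n,\ \gamma\ne1).
\end{equation}

Let $y\in Y(R)$ with $h(y)\ne0$, and let $z\in\bar R^n$ be a lift of $f(y)$. The module $T_y:=\Hom_R(y^*\Omega_{Y/\cO},R)$ is a lattice in the tangent space of the generic fiber at $y$. Through the tangent space of $V$ at $z$, we view it inside $(\Kb^{\sep})^n$. Put $\omega:=dx_1\wedge\dots\wedge dx_n$, and let $\ord\omega(y)$ be the valuation of $\omega$ on a basis of $T_y$. It does not depend on $z$.

By a \emph{ball} we mean either $\bar R^n$ or
\[
B(\tilde x,j):=\{z\in\bar R^n\mid v(z-\tilde x)>j\}\qquad(\tilde x\in\cO^n,\ j\in\ZZ_{\ge0}).
\]
Fix a ball $B$ and let $H$ be its stabilizer in $\Gamma$. If $B=\bar R^n$ we put $j=0$. Note that $B$ is Galois stable and is disjoint from $\gamma B$ for $\gamma\notin H$. Let $Y_B^b$ be the set of $y\in Y(R)$ such that $v(h(y))=b$ and $f(y)$ has a lift in $B$. We define
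\[
\Vol(Y,B):=\sum_{b\ge0}\int_{Y_B^b}\LL^{-\ord\omega}\,d\mu\in\hM\cup\{\infty\}.
\]
Proposition \ref{prop:jets} below shows that each integral is a finite sum of measures of cylinders multiplied by powers of $\LL$.

Suppose that $V\to X$ is \'etale in codimension one. Then $\omega^{\otimes r}$ generates $\cO_X(rK_X)$. On $X$, the function $-r\ord\omega$ is therefore the order of the ideal $\mathcal G$ such that $\mathcal G\cdot\cO_X(rK_X)$ is the image of $(\Omega^n_{X/\cO})^{\otimes r}$. So $\Vol(X,\bar R^n)$ and $\Vol(X,B(0,0))$ are the usual stringy motives $M_{\st}(X)$ and $M_{\st}(X)_o$.

Let $\Delta_H(B)$ be the set of $M\in\Delta_H$ with $\Xi_M\cap B\ne\emptyset$. For $B=B(\tilde x,j)$, an element $z\in\Xi_M$ lies in $B$ if and only if $z-\tilde x\in\pi^j(\rad\cO_M)^n$. This is a condition modulo $\pi^{j+1}$, so $\Delta_H(B)$ is constructible on each $\Delta_H^d$.

\begin{thm}\label{thm:volume}
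In $\hM\cup\{\infty\}$ we have
\[
\Vol(Y,\bar R^n)=\int_{\Delta_\Gamma}\LL^{n-\bv},
\]
and for $B=B(\tilde x,j)$ we have
\[
\Vol(Y,B)=\LL^{-nj}\int_{\Delta_H(B)}\LL^{\bw'}.
\]
\end{thm}

Since $0\in\Xi_M$, we have $\Delta_\Gamma(B(0,0))=\Delta_\Gamma$. So this theorem contains the formulas of Theorem \ref{thm:intro2}.

\subsection{A comparison of jets}

For $y\in Y_B^b$, the lifts of $f(y)$ which lie in $B$ form a single Galois stable $H$-orbit. They define an $H$-torsor $M$ and an element $z\in\Xi_M\cap B$. Conversely, a pair $(M,z)$ defines a point of $X(R)$. If $h(z)\ne0$, this point lifts uniquely to $Y(R)$, by properness. We obtain a bijection
\begin{equation}\label{eq:bijection}
Y_B^b\longleftrightarrow\{(M,z)\mid z\in\Xi_M\cap B,\ v(h(z))=b\}/\cong.
\end{equation}

Write $Y_B^{b,d}$ for the subset where $M\in\Delta^d_H$. It is empty for $d>s^2b$. Indeed, let $\ell$ be a general linear form over $R$. By (\ref{eq:separation}), $\ell(z)$ generates an order of $M$ whose discriminant has valuation at most $s(s-1)b$.

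\begin{lem}\label{lem:local}
Let $y\in Y_B^b$ correspond to $(M,z)$. Let $N>\max\{(r+3)b,j\}$ and $N':=N+rb$.
\begin{enumerate}
\item If $y'\in Y(R)$ and $y'\equiv y\bmod\pi^{N'}$, then $y'\in Y_B^b$, and $y'$ corresponds to $(M,z')$ for some $z'\in z+\pi^N\Xi_M$.
\item The points of $Y(R)$ corresponding to $z+\pi^N\Xi_M$ are congruent to $y$ modulo $\pi$. In any chart containing $y$, their classes modulo $\pi^{N'}$ form a coset of a submodule of $R_{N'}^m$ of length
\[
nrb+\ord\omega(y)-\bv(M).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell$ be the linear form with indeterminate coefficients, and put
\[
F_z(T,\ell):=\prod_{\gamma\in\Gamma}(T-\ell(\gamma z)).
\]
As functions of $z$, the coefficients of this polynomial belong to $\cO[X]$.

(1) We have $v(h(y'))=b$. Let $z'$ be a lift of $f(y')$. Then $F_z\equiv F_{z'}\bmod\pi^{N'}$. Substituting $T=\ell(z')$ and using Gauss's lemma, we get
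\[
\sum_{\gamma\in\Gamma}v(z'-\gamma z)\ge N'.
\]
By (\ref{eq:separation}), at most one summand exceeds $b$. Hence one summand is at least $N$. After changing the lift, we may assume $v(z'-z)\ge N$, and then $z'\in B$.

For $\sigma\in G_{\Kb}$, the point $\sigma*z'$ is also a lift of $f(y')$, and $v(\sigma*z'-z)\ge N$ because $\sigma*z=z$. By (\ref{eq:separation}), $\sigma*z'=z'$. Thus $z'-z\in\Xi_\rho\cap\pi^N\bar R^n=\pi^N\Xi_\rho$.

(2) Let $u_1,\dots,u_n$ be a basis of $\Xi_\rho$. For $P\in\cO[X]$, the polynomial $P(z+\sum t_iu_i)$ in $t$ has Galois invariant integral coefficients, so it lies in $R[t]$. Hence the terms of degree $l$ in the expansion of $\phi(z+\sum t_iu_i)$ have coefficients in $\pi^{-(l+1)b}R$. Since $2N-3b\ge N'$, we obtain, for $u\in\pi^N\Xi_\rho$,
\[
\phi(z+u)\equiv\phi(z)+d\phi_z(u)\bmod\pi^{N'},\qquad d\phi_z(u)\in\pi^{N-2b}R^m.
\]
So the point corresponding to $z+u$ lies in the chart and is congruent to $y$ modulo $\pi$. Modulo $\pi^{N'}$ these points form a coset of $d\phi_z(\pi^N\Xi_\rho)$.

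The tangent space at $y$ is $\Xi_\rho\otimes\Kb$, and $T_y$ is the preimage of $R^m$ under $d\phi_z$. In particular $\pi^N\Xi_\rho\subset T_y$. On the other hand, let $u\in T_y$. The derivative along $u$ of every element of $\cO[X]$ is integral. Differentiating $F_z$ along $u$ and then substituting $T=\ell(z)$, we find that
\[
\ell(u)\prod_{\gamma\ne1}\ell(z-\gamma z)
\]
has integral coefficients. By (\ref{eq:separation}), $v(u)\ge-rb$. Therefore $\pi^{N'}T_y\subset\pi^N\Xi_\rho$. The submodule in question is thus isomorphic to $\pi^N\Xi_\rho/\pi^{N'}T_y$. Its length is the difference of the valuations of the two determinants, which is $(nN'+\ord\omega(y))-(nN+\bv(M))$.
\end{proof}

For $N>\max\{d,j\}$, let $E_N^d\subset D_N^d\times R_N^{sn}$ be the set of triples $(M,\be,z\bmod\pi^N)$ with $z\in\Xi_M\cap B$. For $b<N$, let $E_N^{b,d}$ be the subset where $v(h(z))=b$.

\begin{prop}\label{prop:jets}
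The set $Y_B^{b,d}$ is a cylinder. The function $\ord\omega$ on it, and its map to $\Delta_H^d$, factor through constructible maps on a truncation. For $N\gg0$,
\[
\int_{Y_B^{b,d}}\LL^{-\ord\omega}\,d\mu=\sum_\nu\frac{[E_N^{b,d}\cap\{\bv=\nu\}]}{[G_N]}\,\LL^{-\nu-n(N-1)}.
\]
\end{prop}

\begin{proof}
Take $N>d$ and $N'$ as in Lemma \ref{lem:local}, and put $E:=E_N^{b,d}$. Consider the closed subscheme of $\cA\times\AA^{sn}\times Y$ of triples $(A,z,y)$ such that $z$ is equivariant and $P(z)=P(f(y))$ for all $P\in\cO[X]$. The conditions $A\in P^d$, $z\in B$ and $v(h(y))=b$ define a cylinder in it. By (\ref{eq:greenberg}), the image of this cylinder in $Y_{N'}\times D_N^d\times R_N^{sn}$ is constructible. So are the two projections of that image, which are the truncation $C$ of $Y_B^{b,d}$ and the set $E$. By Lemma \ref{lem:local}(1), $Y_B^{b,d}$ is the full preimage of $C$, hence a cylinder.

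The group $G_N$ acts freely on $E$. Indeed, an automorphism of $M$ moves the chosen geometric point by some $\gamma\in H$. If it fixes $z\bmod\pi^N$, then $\gamma=1$ by (\ref{eq:separation}), and so the automorphism is trivial.

The quotient $E/G_N$ is the set of isomorphism classes of pairs $(M,z\bmod\pi^N)$. By Lemma \ref{lem:local}(1), the bijection (\ref{eq:bijection}) induces a surjection
\[
\theta:C\to E/G_N,
\]
and we have just seen that its graph is constructible. Its fibers are the cosets described in Lemma \ref{lem:local}(2). Their length and $\bv$ are constructible functions on $E/G_N$. Hence $\ord\omega$ is the pull-back of a constructible function on $E/G_N$.

Stratify $E/G_N$ so that on each stratum $S$ we have $\bv=\nu$ and $\ord\omega=a$ constant, and one chart contains all the fibers. By Lemma \ref{lem:coset}, the contribution of $S$ to the integral is
\[
[\theta^{-1}(S)]\,\LL^{-a-n(N'-1)}=[S]\,\LL^{nrb+a-\nu}\,\LL^{-a-n(N'-1)}=[S]\,\LL^{-\nu-n(N-1)}.
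\]
Lemma \ref{lem:free} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
If $\Xi_M\cap B$ is not empty, it is a coset of a submodule of $\Xi_M$. Let $\lambda(M)$ be the colength of this submodule. For $B=\bar R^n$ we have $\lambda=0$. For $B=B(\tilde x,j)$ the submodule is $\pi^j\ker(\Xi_\rho\to\bar\Xi_\rho)$, so that $\lambda=nj+\dim\bar\Xi_\rho$. In both cases we must show that $\Vol(Y,B)=\int_{\Delta_H(B)}\LL^{n-\lambda-\bv}$.

Fix $d$. Applying Lemma \ref{lem:coset} to $E_N^d\to D_N^d$, we get
\begin{equation}\label{eq:total}
\sum_\nu\frac{[E_N^d\cap\{\bv=\nu\}]}{[G_N]}\,\LL^{-\nu-n(N-1)}=\int_{\Delta_H(B)\cap\Delta_H^d}\LL^{n-\lambda-\bv}.
\end{equation}
Given $b_0$, choose $N$ large enough for all $b\le b_0$. By Proposition \ref{prop:jets}, the left side of (\ref{eq:total}) is $\sum_{b\le b_0}\int_{Y_B^{b,d}}\LL^{-\ord\omega}d\mu$ plus the contribution of the locus $v(h(z))>b_0$.

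By Lemma \ref{lem:tuning}, $\pi^d\bar R^n\subset\bar R\,\Xi_\rho$. So the valuation of the polynomial $h(\sum t_iu_i)$ is at most that of the polynomial $h(\pi^dx)$, a bound independent of $M\in\Delta^d_H$. By Lemma \ref{lem:small}(1), the codimension in $\Xi_M/\pi^N$ of the locus $v(h(z))>b_0$ tends to infinity with $b_0$, uniformly in $M$ and $N$. Therefore
\[
\sum_{b\ge0}\int_{Y_B^{b,d}}\LL^{-\ord\omega}\,d\mu=\int_{\Delta_H(B)\cap\Delta_H^d}\LL^{n-\lambda-\bv}.
\]
Now sum over $d$. All terms are effective, and only finitely many $d$ occur for each $b$. So the two orders of summation converge or diverge together, and they give the same value.
\end{proof}

\subsection{Families of torsors}

Let $S$ be the perfection of a finitely generated $\kappa$-algebra. Let $\cO_S$ be the ring of series $\sum[a_i]\pi^i$ with $a_i\in S$. It is $S[[\pi]]$ in equal characteristic and $W(S)\otimes_{W(\kappa)}\cO$ in mixed characteristic. A \emph{family over $S$} is an $H$-torsor over $\cO_S[1/\pi]$. Taking fibers, it defines a map from the $k$-points of $S$ to $\Delta_H$.

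\begin{prop}\label{prop:families}
The map defined by a family meets only finitely many $\Delta^d_H$ and is constructible. Each $\Delta_H^d$ is the image of such a map. These two properties determine the constructible structure of $\Delta_H$.
\end{prop}

\begin{proof}
Take finitely many module generators of a family over $\cO_S[1/\pi]$. Together with their $H$-translates, they embed the family equivariantly into a sum $V$ of regular representations of $\Gamma:=H$. After multiplying them by a power of $\pi$, we get a point $\xi\in X(\cO_S)$.

Let $h_1,\dots,h_l$ be nonzero generators of the ideal $\cO[X]\cap\bigcap_{\gamma\ne1}J_\gamma$. The embedding avoids the fixed loci, so $\pi^b\in(h_1(\xi),\dots,h_l(\xi))$ for some $b$. Hence at each $k$-point some $h_i(\xi)$ has valuation at most $b$. The first assertion now follows from Proposition \ref{prop:jets}, applied to $Y=X$, $B=\bar R^n$ and $h=h_i$.

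For the second, consider all presentations $\cO_M=R[T]/(\varphi)$, $\gamma T=g_\gamma(T)$, with $M\in\Delta_H^d$ and $\deg g_\gamma<s$. Their reductions modulo $\pi^{3d+2}$ form a constructible set, which we may identify with the $k$-points of some $S$. The digits give polynomials $\varphi$ and $g_\gamma$ over $\cO_S$. In $\cO_S[T]/(\varphi)$ we have $\varphi(g_\gamma)\equiv0\bmod\pi^{3d+2}$, and $\varphi'(T)$ and $\varphi'(g_\gamma)$ divide $\pi^d$.

Hensel's lemma gives roots $\tilde g_\gamma\equiv g_\gamma\bmod\pi^{2d+2}$, each unique in its class modulo $\pi^{d+1}$. By uniqueness they define an $H$-action. The product $\prod_{\gamma\ne1}(T-\tilde g_\gamma)$ is congruent to $\varphi'(T)$ modulo $\pi^{d+1}$, so it divides $\pi^d$. We therefore get a torsor on inverting $\pi$. By Lemmas \ref{lem:cylinder} and \ref{lem:rigid}, its fibers are the torsors we started from.

Finally, suppose that two constructible structures have these properties. The graph of the identity map between them is then covered by the images of families, so it is constructible on each $\Delta_H^d$.
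\end{proof}

\section{A comparison of the two weights}\label{sec:compare}

The goal of this section is the following.

\begin{thm}\label{thm:weights}
Suppose that $V\to X$ is \'etale in codimension one and that there is a crepant resolution $f:Y\to X$. Then $\bar\Xi_\rho=(k^n)^I$ for every continuous homomorphism $\rho:G_{\Kb}\to\Gamma$, where $I$ is the image of $\rho$. In particular, $\bw=\bw'$.
\end{thm}

Crepancy means that
\begin{equation}\label{eq:crepant}
\text{$Y$ is smooth and $\omega^{\otimes r}$ generates $(\Omega^n_{Y/\cO})^{\otimes r}$.}
\end{equation}
This condition is preserved by extension of the discrete valuation ring, so in this section we assume $K=\Kb$. Under (\ref{eq:crepant}) we have $\ord\omega=0$. By Lemma \ref{lem:small}(2), if $C$ is a cylinder with $C\cap\{v(h)=b\}=Y_B^b$ for all $b$, then
\begin{equation}\label{eq:volcyl}
\Vol(Y,B)=\mu(C).
\end{equation}

Fix $x\in k^n$ with stabilizer $H\subset\Gamma$ of order $s$, and fix a lift $\tilde x\in R^n$. We have $v(\gamma\tilde x-\tilde x)\ge1$ for $\gamma\in H$, but $\tilde x$ need not be fixed by $H$. We first show that a tuning submodule which comes close to $\tilde x$ at all must come closer than a definite distance. We then enlarge $K$ in steps too small to cross this gap.

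\subsection{A gap}

Let $L/K$ be a finite separable extension with ramification index $e$, and put $v_L:=ev$. Let $B_j$ be the ball $\{v_L(z-\tilde x)>j\}$. For $0\le j<e$ its stabilizer is $H$. We write $\Delta_{H,L}$ for the moduli space of $H$-torsors over $L$.

\begin{prop}\label{prop:gap}
If $0\le j<e/s$, then $\Delta_{H,L}(B_j)=\Delta_{H,L}(B_0)$.
\end{prop}

\begin{proof}
We first pass to the special fiber. By the codimension hypothesis, $\Gamma$ acts freely on a dense open subset of $V_k$. So $\bar X:=V_k/\Gamma$ is the normalization of $(X_k)_{\mathrm{red}}$. Since $X$ is normal, $f$ has connected fibers and is an isomorphism over the generic point of $X_k$. Hence the smooth scheme $Y_k$ is integral, and it maps properly and birationally to $\bar X$. Restricting (\ref{eq:crepant}) to $Y_k$, we see that
\[
\bar Y:=Y_k\otimes k[[t]]\to\bar X\otimes k[[t]]
\]
satisfies (\ref{eq:crepant}) over $k[[t]]$. Let $\bar B_j$ be the ball $B(x,j)$ over $k[[t]]$. Its center $x$ is fixed by $H$, so it lies in the tuning submodule of every $H$-torsor. Theorem \ref{thm:volume} therefore gives
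\begin{equation}\label{eq:scaling}
\Vol(\bar Y,\bar B_j)=\LL^{-nj}\Vol(\bar Y,\bar B_0).
\end{equation}

Next we describe the balls by congruences. With $\ell$ the generic linear form, put
\[
\Psi(z):=\prod_{\gamma\in\Gamma}\ell(\gamma z-\tilde x).
\]
Its coefficients belong to $\cO[X]$, and $v_L(\Psi(z))=\sum_\gamma v_L(\gamma z-\tilde x)$. This sum vanishes unless some translate of $z$ reduces to $x$. If $z$ reduces to $x$, then the summands with $\gamma\notin H$ vanish, and for $\gamma\in H$ we have
\[
\min\{v_L(\gamma z-\tilde x),e\}=\min\{v_L(z-\tilde x),e\}.
\]
Thus, for $j<e$, the orbit of $z$ meets $B_j$ if and only if $v_L(\Psi(z))>sj$. The same holds for $\bar B_j$ and the reduction of $\Psi$.

If $sj<e$, this condition defines cylinders of level $e$ in $Y(\cO_L)$ and in $\bar Y(k[[t]])$. Sending a uniformizer of $L$ to $t$ gives an isomorphism of $k$-algebras $\cO_L/\pi\cO_L\cong k[t]/(t^e)$ which preserves digits. Under it,
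\[
Y(\cO_L/\pi\cO_L)=Y_k(k[t]/(t^e)),
\]
and the two cylinders are defined by the same constructible subset of this set. Both schemes are smooth, so (\ref{eq:volcyl}) gives $\Vol(Y_{\cO_L},B_j)=\Vol(\bar Y,\bar B_j)\ne\infty$. This also holds for $j=0$.

Combining these equalities with (\ref{eq:scaling}) and with Theorem \ref{thm:volume} over $L$, we obtain
\[
\int_{\Delta_{H,L}(B_j)}\LL^{\bw'}=\int_{\Delta_{H,L}(B_0)}\LL^{\bw'}\ne\infty.
\]
The first domain is contained in the second. The integral over the difference is a vanishing sum of effective terms, so the difference is empty.
\end{proof}

\subsection{Towers with small differents}

For finite separable extensions $K\subset L\subset L'$, let $\delta(L'/L)$ be the valuation under $v$ of the different of $L'/L$. Write $e_L$ for the ramification index of $L/K$.

\begin{lem}\label{lem:tower}
Suppose that $k$ has characteristic $p>0$. Let $\epsilon>0$ and $e_L\ge4/\epsilon$. For every finite separable extension $F/L$, there is a tower of finite separable extensions $L=L_0\subset L_1\subset\dots\subset L_m$ such that $F\subset L_m$ and $\delta(L_{i+1}/L_i)\le\epsilon$ for all $i$.
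\end{lem}

\begin{proof}
We may assume that $F/L$ is Galois. Its group is solvable, so by induction we may assume that it is cyclic of prime degree. If the degree is not $p$, then $\delta(F/L)<1/e_L\le\epsilon$. Otherwise, if $b$ is the ramification break, we have
\[
\delta(F/L)=\frac{(p-1)(b+1)}{pe_L}.
\]

Suppose that this exceeds $\epsilon$. Since $2/e_L\le\epsilon/2$, there is a positive integer $b'$ prime to $p$ such that
\[
\frac\epsilon2\le\frac{(p-1)(b'+1)}{pe_L}\le\epsilon.
\]
Then $b'<b\le p\,v_L(p)/(p-1)$. So, for a uniformizer $\pi_L$, the polynomial $T^p-T-\pi_L^{-b'}$ defines a cyclic extension $L'/L$ of degree $p$ with break $b'$. For these two facts see \cite[III, \S2]{FV}. By construction $\epsilon/2\le\delta(L'/L)\le\epsilon$.

The group $\Gal(FL'/L)\cong(\ZZ/p)^2$ has upper breaks $b'<b$, and its last nontrivial ramification subgroup is $\Gal(FL'/L')$ \cite[IV, \S3]{Se}. Hence $FL'/F$ has break $b'$, and $\delta(FL'/F)=\delta(L'/L)/p$. The transitivity of the different gives
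\[
\delta(FL'/L')=\delta(F/L)-\Bigl(1-\frac1p\Bigr)\delta(L'/L)\le\delta(F/L)-\frac\epsilon4.
\]
We replace $F/L$ by $FL'/L'$ and repeat. After finitely many steps the different has valuation at most $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
Let $x\in(k^n)^I$, so that $\rho$ takes values in the stabilizer $H$ of $x$. We must find $z\in\Xi_\rho$ reducing to $x$. If $k$ has characteristic zero, the average of the $I$-translates of $\tilde x$ will do. So let $k$ have characteristic $p>0$. For a finite separable extension $L/K$, put
\[
V_\rho(L):=\{z\in(K^{\sep})^n\mid\sigma*z=z\text{ for all }\sigma\in G_L\},\qquad a(L):=\sup_{z\in V_\rho(L)}v(z-\tilde x).
\]
The assertion is that $a(K)>0$.

Put $\epsilon:=1/(2s)$. We apply Proposition \ref{prop:gap} to $\rho|_{G_L}$, with $j$ the largest integer less than $e_L/s$. It shows that $a(L)>0$ implies $a(L)>1/s-1/e_L$. In particular,
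\begin{equation}\label{eq:gap}
e_L\ge4/\epsilon\ \text{ and }\ a(L)>0\quad\Longrightarrow\quad a(L)>\epsilon.
\end{equation}

Let $L\subset L'$, and let $c\in L'$ have trace $1$ over $L$. For $z\in V_\rho(L')$, the element
\[
z':=\sum_{\sigma\in G_L/G_{L'}}\sigma*(cz)
\]
lies in $V_\rho(L)$, and $z'-\tilde x=\sum_\sigma\sigma(c)(\sigma*z-\tilde x)$. Since $v(\sigma*\tilde x-\tilde x)\ge1$, we have $v(\sigma*z-\tilde x)\ge\min\{v(z-\tilde x),1\}$. Hence
\begin{equation}\label{eq:trace}
a(L)\ge\min\{a(L'),1\}+v(c).
\end{equation}
The trace maps the inverse different onto $\cO_L$, so $c$ can be chosen with $v(c)\ge-\delta(L'/L)$.

Choose an extension $L_0/K$ whose degree is prime to $p$ and at least $4/\epsilon$. By Lemma \ref{lem:tower}, there is a tower $L_0\subset\dots\subset L_m$ with $\delta(L_{i+1}/L_i)\le\epsilon$ such that $\rho$ is trivial on $G_{L_m}$. Then $\tilde x\in V_\rho(L_m)$, so $a(L_m)=\infty$.

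If $a(L_{i+1})>\epsilon$, then $a(L_i)>0$ by (\ref{eq:trace}), and so $a(L_i)>\epsilon$ by (\ref{eq:gap}). By descending induction, $a(L_0)>\epsilon$. Finally, (\ref{eq:trace}) for $L_0/K$ with the unit $c=1/[L_0:K]$ gives $a(K)>0$.
\end{proof}

\section{The McKay correspondence}\label{sec:mckay}

\subsection{Crepant resolutions}

We prove Conjecture \ref{conj}, together with its analogue at every rational point of $V_\kappa$.

\begin{thm}\label{thm:main}
Suppose that $V\to X$ is \'etale in codimension one, and let $f:Y\to X$ be a crepant resolution. For $x\in V(\kappa)$, let $\Gamma_x$ be its stabilizer and $Z_x$ the fiber of $f$ over its image. Then in $\hM$ we have
\[
[Z_x]=\int_{\Delta_{\Gamma_x}}\LL^{\bw},\qquad[Y_\kappa]=\int_{\Delta_\Gamma}\LL^{n-\bv}.
\]
If $\kappa=\FF_q$, then the fiber $Z$ over the origin satisfies
\[
\sharp Z(\kappa)=\frac1{\sharp\Gamma}\sum_{\rho\in\Hom_{\mathrm{cont}}(G_K,\Gamma)}q^{\bw(\rho)}.
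\]
\end{thm}

\begin{proof}
Let $\tilde x\in\cO^n$ lift $x$, and put $B:=B(\tilde x,0)$. Its stabilizer is $\Gamma_x$. The points of $Y(R)$ which reduce into $Z_x$ form a cylinder of measure $[Z_x]$, and so $\Vol(Y,B)=[Z_x]$ by (\ref{eq:volcyl}). By Theorem \ref{thm:weights}, we have $x\in\bar\Xi_\rho$ for every $\rho$ with values in $\Gamma_x$. Thus $\Delta_{\Gamma_x}(B)=\Delta_{\Gamma_x}$, and $\bw'=\bw$ on this set. Theorem \ref{thm:volume} now gives the first formula. Applied to $B=\bar R^n$, it gives the second.

Let $\kappa=\FF_q$. The stringy point count $\sharp_{\st}(X)_o$ is $q^n$ times the measure, with respect to $|\omega^{\otimes r}|^{1/r}$, of the set of points of $X(\cO)$ through $o$. Yasuda's theorem (\cite{Y17}; see also \cite[Sections 1 and 4]{WY2}) states that, under our hypothesis on $V\to X$,
\[
\sharp_{\st}(X)_o=\frac1{\sharp\Gamma}\sum_\rho q^{\bw'(\rho)}.
\]
Up to null sets, $f$ identifies the set in question with the set of points of $Y(\cO)$ through $Z$. By (\ref{eq:crepant}), each residue class of $Y(\cO)$ has measure $q^{-n}$. So the left side is $\sharp Z(\kappa)$, and Theorem \ref{thm:weights} completes the proof.
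\end{proof}

\subsection{The Hilbert scheme of points}

Let $\iota$ be the defining permutation representation of $S_n$. Let $\ba$ be its Artin conductor, that is, the discriminant exponent of the \'etale algebra of degree $n$ attached to an $S_n$-torsor. Let $P(n,i)$ be the number of partitions of $n$ into exactly $i$ parts.

\begin{cor}\label{cor:hilb}
For every local field $K$, and with $\bw$ the weight of $\iota\oplus\iota$, we have in $\hM$
\[
\int_{\Delta_{S_n}}\LL^{\bw}=\sum_{m=0}^{n-1}P(n,n-m)\LL^m,\qquad\int_{\Delta_{S_n}}\LL^{-\ba}=\sum_{m=0}^{n-1}P(n,n-m)\LL^{-m}.
\]
\end{cor}

\begin{proof}
The Hilbert--Chow morphism $\Hilb^n(\AA^2_\cO)\to\AA^{2n}_\cO/S_n$ is a crepant resolution \cite[Section 5.4]{WY1}. For the representation $\iota\oplus\iota$ we have $\bv=\ba$ \cite[Theorem 4.8]{WY1}. The cell decompositions of \cite{ES}, which are valid over any field \cite{CV}, give
\[
[Z]=\sum_{m=0}^{n-1}P(n,n-m)\LL^m,\qquad[\Hilb^n(\AA^2_\kappa)]=\sum_{m=0}^{n-1}P(n,n-m)\LL^{2n-m}.
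\]
Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
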